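\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{main}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{{\mathbb S^2}}
\newcommand{\pr}{\partial}
\newcommand{\les}{\lesssim}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\TT}{\mathbf T}
\newcommand{\Lb}{\underline L}
\newcommand{\EE}{\mathcal E}
\newcommand{\FF}{\mathcal F}
\newcommand{\ho}{\mathring h}
\newcommand{\no}{\mathring\nabla}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\operatorname{Ric}}

\begin{document}
\title[Rough solutions via Kirchhoff's formula]
{Rough solutions of the Einstein vacuum equations via Kirchhoff's formula}
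\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem of Klainerman and Rodnianski that, in wave
coordinates, the lifespan of a solution of the Einstein vacuum equations is
controlled by the $H^s$ norm of its data, for any $s>2$. Kirchhoff's formula
bounds a linear wave pointwise by its source and its energy flux. The energy
identity bounds the flux by the source and the pointwise size of the wave.
Together the two bounds give the required Strichartz estimate, without any
dispersive inequality. The proof applies to general quasilinear wave systems in
three space dimensions.
\end{abstract}
\maketitle

\section{Introduction}

Let $\mathbf g$ be a Ricci flat Lorentz metric on a slab in $\R^{1+3}$, written
in wave coordinates $(t,x)$. Its components solve the reduced Einstein equations
\begin{equation}\label{einstein}
\mathbf g^{\alpha\beta}\pr_\alpha\pr_\beta\mathbf g_{\mu\nu}
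=N_{\mu\nu}(\mathbf g,\pr\mathbf g).
\end{equation}
With $\phi=\mathbf g-\mathbf m$, where $\mathbf m$ is the Minkowski metric, this
is a special case of the system
\begin{equation}\label{system}
g^{\alpha\beta}(\phi)\,\pr_\alpha\pr_\beta\phi=N(\phi,\pr\phi).
\end{equation}
Here $\phi$ takes values in an open set $U\subset\R^d$ containing $0$, and
$\pr=(\pr_t,\nabla)$. The nonlinearity is a quadratic form in $\pr\phi$ with
coefficients smooth on $U$. The matrix $g^{\alpha\beta}$ is smooth and Lorentzian
on $U$, with $g^{00}<0$, so that the level sets $\Sigma_t$ of $t$ are
spacelike.\footnote{In \cite{KR1} the vector $\pr_t$ is also timelike. This open
condition may be included in the definition of $U$. Our argument does not use it.}

We call $\phi$ a \emph{classical solution} on $[0,T]$ if it is continuous, takes
values in a compact subset of $U$, tends to $0$ as $|x|\to\infty$, and
$\pr\phi\in C([0,T];H^{\si-1})$ for some $\si>5/2$. Such solutions are provided by
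the standard local theory; see \cite{HKM}, and \cite{CB} for the first result on
\eqref{einstein}.

\begin{theorem}\label{classical}
Let $\si>5/2$ and let $K\subset U$ be compact. Suppose that $\phi(0)$ is
continuous, takes values in $K$, tends to $0$ at infinity, and
$\pr\phi(0)\in H^{\si-1}$. Then \eqref{system} has a unique classical solution,
with $\pr\phi\in C([0,T];H^{\si-1})$, where $T>0$ depends only on $\si$, $K$ and
a bound for $\|\pr\phi(0)\|_{H^{\si-1}}$. If the data are in $C_c^\infty$, the
solution is smooth and compactly supported in $x$ for as long as it exists.
\end{theorem}

Our aim is to give a short and complete proof of the following result.

\begin{main}
Let $s>2$ and $M>0$, and let $K\subset U$ be compact. There is
$T_*=T_*(s,K,M)>0$ such that every classical solution of \eqref{system} with
\[
\phi(0,\R^3)\subset K,\qquad \|\pr\phi(0)\|_{H^{s-1}}\le M
\]
extends as a classical solution to $[0,T_*]$. On this interval
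\[
\|\pr\phi\|_{L^2_tL^\infty_x}\le1,\qquad
\|\pr\phi\|_{L^\infty_tH^{\si-1}}\le C(\si,s,K,M)\,\|\pr\phi(0)\|_{H^{\si-1}}
\quad(\si\ge2).
\]
\end{main}

\begin{remark}
For Ricci flat solutions of \eqref{einstein} this is the Main Theorem of
Klainerman and Rodnianski \cite{KR1}. The set $K$ records the nondegeneracy
constants of the initial metric, on which the constants of \cite{KR1} also depend
(they are called $c$ and $\Lambda_0$ there). We use neither the constraint
equations nor the wave coordinate condition. The lifespan bound for general
equations is due to Smith and Tataru \cite{ST}, and in that generality the range
$s>2$ is sharp \cite{Li}. As in \cite{KR1}, the statement concerns classical
solutions; we do not discuss uniqueness for rougher data.
\end{remark}

The difficulty is to bound $\pr\phi$ in $L^2_tL^\infty_x$, that is, to prove a
Strichartz estimate for a metric which is no smoother than the solution. The first
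results below $s=5/2$ were obtained by Bahouri and Chemin \cite{BC} and by Tataru,
who reached $s>13/6$ in \cite{Ta}. Klainerman and Rodnianski \cite{KR0} went
further by combining the vector field method of \cite{Kl} with the observation that
$\Ric(L,L)$ is, to leading order, a derivative along the null vector $L$.

The range $s>2$ has been reached in three ways. The proof in \cite{KR1,KR2,KR3}
truncates the metric in frequency and derives a dispersive inequality from a
conformal energy estimate. It needs a foliation by light cones, derivatives of its
connection coefficients transversal to the cones, and an analysis of the Ricci
curvature created by the truncation. Smith and Tataru \cite{ST} build a wave packet
parametrix on a family of null foliations, and estimate the orthogonality and the
overlaps of the packets. Wang \cite{W1,W2} simplified the first approach by working
with the untruncated metric. Her proofs still pass through the dispersive
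inequality, the conformal energy and the mass aspect function of a null foliation.
The bounded $L^2$ curvature theorem \cite{KRS} treats a geometric version of the
endpoint $s=2$, by a much longer argument.

The proof below uses none of these constructions. Let $\Box_g\psi=F$, where $F$ has
size one in $L^2_tL^1_x$ and varies on the scale $\de$. Let $Z$ be the
$L^2_tL^\infty_x$ norm of $\psi$, and let $\EE^2$ measure its energy and its flux
through light cones. Kirchhoff's formula and the energy identity give, respectively,
\begin{equation}\label{loop}
Z\les\de^{-1}|\log\de|+\EE,\qquad \EE^2\les\de^{-1}(Z+\EE).
\end{equation}
Hence $\EE\les\de^{-1}|\log\de|^{1/2}$, which is the dual form of the Strichartz
estimate. The remainder $\EE$ in Kirchhoff's formula has no decay, so it would not
yield a dispersive inequality. In \eqref{loop} it is harmless. To bound the
remainder in this way we need only one cone at a time, and only one angular
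derivative of its second fundamental form.

To our knowledge, the derivation of the Strichartz estimate from \eqref{loop} is
new. The other ingredients have earlier sources. Kirchhoff's formula on a curved
background goes back to Sobolev \cite{So} and Choquet-Bruhat \cite{CB}. We use a
variant of the form in \cite{KR4}, where the remainder lives on the cone; that
paper credits this feature to Moncrief. Estimating such cone integrals by the flux
is the method of \cite{EM,KR5}. The pairing of the Raychaudhuri and Codazzi
equations comes from \cite{CK}, the treatment of $\Ric(L,L)$ from \cite{KR0}, and
the use of the flux to control rough null hypersurfaces from \cite{KR2,ST}. The use
of an $L^{2+}$ flux on the cones of the untruncated metric is due to Wang, and our
Cone Theorem is in substance a small part of the estimates of \cite{W1,W2}.
Absorption arguments for Strichartz constants, of other kinds, appear in
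\cite{Kl,KR1,Ha}.

No estimate from these works is assumed. Apart from Theorem \ref{classical} we use
only textbook facts: the Sobolev, Bernstein, Hardy and Moser inequalities, the
solvability of linear wave equations with smooth coefficients, and the $L^p$
estimate for one fixed elliptic operator on the round sphere.

\section{Reduction to a Strichartz estimate}\label{s:reduction}

We list the steps which reduce the Main Theorem to a linear estimate. Those that
need further argument are proved in Section \ref{s:steps}.

\begin{itemize}
\item \emph{Normalization.}
Since Sobolev norms increase with the index, we may assume $2<s\le5/2$. Dividing
\eqref{system} by $-g^{00}$, we may assume $g^{00}=-1$. Let $g$ be the metric with
inverse $g^{\alpha\beta}(\phi)$, and let $D,\Gamma,dV,\Box$ be its connection,
Christoffel symbols, volume element and wave operator. The future unit normal to
$\Sigma_t$ is $\TT=-g^{0\alpha}\pr_\alpha$, and
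\begin{equation}\label{box}
\Box u=g^{\alpha\beta}\pr_\alpha\pr_\beta u+O(|\pr\phi||\pr u|).
\end{equation}

\item \emph{Bootstrap assumption.}
It suffices to treat $C_c^\infty$ data. Let $\phi$ be the corresponding smooth
solution on $[0,T]$, and assume
\begin{equation}\label{boot}
\|\pr\phi\|_{L^2L^\infty}\le1.
\end{equation}
Mixed norms are taken over $[0,T]\times\R^3$, with the time norm outside. Since
$|\phi(t,x)-\phi(0,x)|\le T^{1/2}$, for small $T$ the values of $\phi$ stay in a
fixed compact set $K'\subset U$. Implicit constants depend only on $s,K,M$ and the
system, and $T\le1$ is always assumed small in terms of them.

\item \emph{Dyadic decomposition.}
Let $P_{\le\mu}$ be the usual smooth Fourier multiplier in $x$, equal to $1$ for
$|\xi|\le\mu$ and to $0$ for $|\xi|\ge2\mu$. Put $P_1=P_{\le1}$ and
$P_\la=P_{\le\la}-P_{\le\la/2}$ for $\la=2,4,\dots$, and write $\phi_\la=P_\la\phi$.
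The letter $u$ will denote a smooth function on the slab, all of whose derivatives
decrease rapidly in $x$. We set
\[
\|u\|_E=\|\pr u\|_{L^\infty L^2}+\|\Box u\|_{L^1L^2}.
\]
\end{itemize}

The following bounds come from energy estimates alone.

\begin{proposition}[Background estimates]\label{background}
Under \eqref{boot},
\begin{align}
\|\pr\phi\|_{L^\infty H^{\si-1}}&\les_\si\|\pr\phi(0)\|_{H^{\si-1}}
\qquad(\si\ge2),\label{bg1}\\
\|\phi_\la\|_E+\la^{-1}\|\nabla\phi_\la\|_E&\les\la^{1-s},\label{bg2}\\
\|\pr^2\phi_\la\|_{L^2L^\infty}&\les\la.\label{bg3}
\end{align}
\end{proposition}

The linear estimate is the following.

\begin{theorem}[Strichartz estimate]\label{strichartz}
Under \eqref{boot}, for every $u$ and $0<\de\le1/2$,
\[
\|\pr u\|_{L^2L^\infty}\les
\de^{-1}|\log\de|^{1/2}\|u\|_E+\de\,\|\pr^2u\|_{L^2L^\infty}.
\]
\end{theorem}

Apply it with $u=\phi_\la$ and $\de=\la^{-s/2}$ for $\la>\Lambda$, and use
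Bernstein's inequality for $P_{\le\Lambda}\phi$. By Proposition \ref{background},
\[
\|\pr\phi\|_{L^2L^\infty}\les
T^{1/2}\Lambda^{1/2}+\sum_{\la>\Lambda}\la^{1-s/2}(\log\la)^{1/2}.
\]
The dyadic series converges because $s>2$. Choosing $\Lambda$ large and then $T_*$
small, we find that for $T\le T_*$ the assumption \eqref{boot} implies
\begin{equation}\label{improved}
\|\pr\phi\|_{L^2L^\infty}\le\tfrac12.
\end{equation}

\section{The Cone Theorem and the Representation Theorem}

\subsection*{The energy identity}
For two functions $u,\psi$ let
\[
Q[u,\psi]_{\alpha\beta}=\tfrac12\big(\pr_\alpha u\,\pr_\beta\psi
+\pr_\beta u\,\pr_\alpha\psi-g_{\alpha\beta}g^{\mu\nu}\pr_\mu u\,\pr_\nu\psi\big).
\]
If the components of the vector field $Y$ are smooth functions of $\phi$, then
\begin{equation}\label{div}
D^\alpha\big(Q[u,\psi]_{\alpha\beta}Y^\beta\big)
=\tfrac12(\Box u\,Y\psi+\Box\psi\,Yu)+O(|\pr\phi||\pr u||\pr\psi|).
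\end{equation}
Since $Q[u,u](\TT,\TT)\approx|\pr u|^2$, Gronwall's inequality and \eqref{boot} give
\begin{equation}\label{energy}
\|\pr u(t)\|_{L^2}\les\|\pr u(0)\|_{L^2}+\int_0^t\|\Box u(t')\|_{L^2}\,dt'.
\end{equation}

\subsection*{The future cone of a point}
Fix $p=(t_0,x_0)$ with $0\le t_0<T$, and put $r_*=T-t_0$. At $p$ the metric has the
form $-dt^2+g_{ij}(dx^i+\mathbf v^idt)(dx^j+\mathbf v^jdt)$. When working on the cone
of $p$ we replace $x$ by
\[
(g_{ij}(p))^{1/2}\big(x-x_0+(t-t_0)\mathbf v(p)\big),
\]
so that $p=(t_0,0)$ and $g(p)=\mathbf m$. This affine change preserves each
$\Sigma_t$ and the form of \eqref{system}. Its linear part is bounded, with bounded
inverse, uniformly in $p$. Hence all the estimates above remain valid, up to
constants, for the same scalar functions $\phi$ and $\phi_\la$.

For $\om\in\Sp$ let $X(r,\om)=(t_0+r,x(r,\om))$ be the null geodesic from $p$ with
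initial velocity $(1,\om)$, parametrized by time. Its velocity $L=\pr_rX$ satisfies
\begin{equation}\label{geodesic}
L^0=1,\qquad \pr_rL^\mu+\Gamma^\mu_{\alpha\beta}L^\alpha L^\beta=\kappa L^\mu,
\qquad \kappa=\Gamma^0_{\alpha\beta}L^\alpha L^\beta .
\end{equation}
A null vector with $L^0=1$ is bounded, so $X$ is defined and smooth on
$[0,r_*]\times\Sp$. Let $A,B,C$ refer to coordinates on $\Sp$, and put
$X_A=\pr_AX$. From $\pr_r\,g(L,X_A)=\kappa\,g(L,X_A)$ and $X_A|_{r=0}=0$ we get
$g(L,X_A)=0$. Define tensors on $\Sp$ by
\[
h_{AB}=r^{-2}g(X_A,X_B),\qquad \theta_{AB}=\tfrac12\pr_rh_{AB}.
\]
They are smooth up to $r=0$, because $X_A/r$ is. At $r=0$ the tensor $h$ is the
round metric $\ho$.

Functions on spacetime, such as the components $\pr_\alpha\phi$, are regarded as
functions of $(r,\om)$ by composition with $X$. Norms on $\Sp$ are taken with
respect to $\ho$, its connection $\no$ and its measure $d\om$. We use the space
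\[
W=W^{1,s}(\Sp),
\]
whose Lebesgue exponent is the number $s$ of the Main Theorem. Since $s>2$, it is
an algebra contained in $L^\infty$. Finally we put
\begin{gather*}
\bar\pr u=(r\pr_ru,\no u),\qquad
\FF_p[u]=\|\bar\pr u\|_{L^2([0,r_*]\times\Sp,\,dr\,d\om)},\\
G(r)=\|\pr\phi\|_W,\qquad \Theta(r)=G(r)+\|\theta\|_W,\qquad
\langle f\rangle(r)=\frac1r\int_0^rf .
\end{gather*}
Hardy's inequality states that
$\|\langle f\rangle\|_{L^2(0,r)}\le2\|f\|_{L^2(0,r)}$.

\begin{definition}
Let $\eta>0$ be a small constant, to be fixed in Section \ref{s:cone}. The cone is
\emph{regular up to $r_1$} if, for $0\le r\le r_1$,
\begin{equation}\label{regular}
\|h-\ho\|_W+\|L-(1,\om)\|_W+\|\phi-\phi(p)\|_W\le\eta .
\end{equation}
\end{definition}

\begin{lemma}[Trace and flux inequalities]\label{traceflux}
Suppose that the cone is regular up to $r_1$. Then for $0<r\le r_1$ the map
$x(r,\cdot)$ embeds $\Sp$ as a radial graph $S_r$. For $f\in C_c^\infty(\R^3)$,
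\begin{equation}\label{trace}
r^2\int_\Sp|f(x(r,\om))|\,d\om\les\|\nabla f\|_{L^1(\R^3)}.
\end{equation}
If $\Omega$ is the solid cone enclosed by these spheres, then
\begin{equation}\label{flux}
\int_0^{r_1}\!\!\int_\Sp|\bar\pr u|^2\,d\om\,dr
\les\|\pr u\|_{L^\infty L^2}^2+\Big|\int_\Omega\Box u\,\TT u\,dV\Big|
\les\|u\|_E^2 .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{regular} we have $x=r(\om+O(\eta))$ and $g=\mathbf m+O(\eta)$ on the cone.
For a unit vector $e\in T_\om\Sp$, the bound on $h$ gives
$|\pr_ex|=r(1+O(\eta))$, and $g(L,\pr_eX)=0$ gives $\om\cdot\pr_ex=O(\eta r)$. So the
differential of $\om\mapsto\vartheta=x/|x|$ changes lengths by a factor
$1+O(\eta)$. This map is therefore a covering of $\Sp$, hence a diffeomorphism.
Thus $S_r=\{R(\vartheta)\vartheta\}$ with $R\approx r$ and $d\vartheta\approx d\om$.
We obtain \eqref{trace} by integrating in $\vartheta$ the inequality
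\[
R^2|f(R\vartheta)|\le\int_R^\infty|\nabla f(\ell\vartheta)|\,\ell^2\,d\ell .
\]

In the divergence theorem on $\Omega$, a vector field $J$ contributes
$\pm\iint g(J,L)\,r^2d\mu_h\,dr$ on the lateral boundary, where
$d\mu_h\approx d\om$ is the area element of $h$. Moreover
\[
Q[u,u](\TT,L)=\tfrac12\big((\pr_ru)^2+r^{-2}h^{AB}\pr_Au\,\pr_Bu\big).
\]
Integrating \eqref{div} over $\Omega$, with $\psi=u$ and $Y=\TT$, gives \eqref{flux}.
\end{proof}

The next two theorems hold under \eqref{boot}, uniformly in $p$.

\begin{theorem}[Cone Theorem]\label{cone}
The cone of $p$ is regular up to $r_*$, and
\[
\int_0^{r_*}\Theta(r)^2\,dr\les1 .
\]
\end{theorem}

\begin{theorem}[Representation Theorem]\label{rep}
If $\psi$ is smooth and vanishes near $t=T$, then
\[
|\psi(p)|\les\int_0^{r_*}\!\!\int_\Sp r\,|\Box\psi|\,d\om\,dr+\FF_p[\psi].
\]
\end{theorem}

Each of the next three sections uses only results proved in this section or after
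it. Proposition \ref{background}, which comes last, uses only \eqref{energy}.

\section{Proof of the Strichartz estimate; Theorem \ref{strichartz}}

Let $\rho\in C_c^\infty(\R^{1+3})$ be even, with integral one and support in the
unit ball, and put $\rho_\de=\de^{-4}\rho(\cdot/\de)$. Let $I=(\de,T-\de)$, which may
be empty. Take $f\in C_c^\infty(I\times\R^3)$ with $\|f\|_{L^2L^1}\le1$, and set
\[
F=\rho_\de*f,\qquad w(t)=\de^{-1}\int_{|t-t'|\le\de}\|f(t')\|_{L^1}\,dt'.
\]
Then $F\in C_c^\infty((0,T)\times\R^3)$, and
\begin{equation}\label{source}
\begin{gathered}
\|F(t)\|_{L^1}+\de\|\pr F(t)\|_{L^1}+\de^3\|F(t)\|_{L^\infty}\les w(t),\\
\|w\|_{L^2}\les1,\qquad \|w\|_{L^\infty}\les\de^{-1/2}.
\end{gathered}
\end{equation}
Let $\psi$ solve $\Box\psi=F$ with zero data at $t=T$. It is smooth, compactly
supported in the slab, and zero near $t=T$. By the Cone Theorem
$|\bar\pr\psi|\les|\pr\psi|$ on every cone. So the quantities
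\[
Z=\|\psi\|_{L^2L^\infty},\qquad
\EE=\|\pr\psi\|_{L^\infty L^2}+\sup_p\FF_p[\psi]
\]
are finite. We prove the two inequalities \eqref{loop}.

\medskip\noindent\textbf{Estimate for $Z$.}
On the cone of any $p=(t_0,x_0)$, the bounds \eqref{source} and \eqref{trace} give
\[
r\int_\Sp|F|\,d\om\les\min\big(r\de^{-3},\,r^{-1}\de^{-1}\big)\,w(t_0+r)
\les\frac{w(t_0+r)}{\de\,(r+\de)} .
\]
The right side does not depend on $x_0$. By the Representation Theorem,
\[
\|\psi(t_0)\|_{L^\infty}\les\de^{-1}\int_0^1\frac{w(t_0+r)}{r+\de}\,dr+\EE .
\]
Taking the $L^2$ norm in $t_0$ we obtain
\begin{equation}\label{Z}
Z\les\de^{-1}|\log\de|+\EE .
\end{equation}

\medskip\noindent\textbf{Estimate for $\EE$.}
Integrate \eqref{div}, with $u=\psi$ and $Y=\TT$, over the slabs
$[t,T]\times\R^3$. The error term is $O(T^{1/2}\|\pr\psi\|_{L^\infty L^2}^2)$ and can
be absorbed. Together with the first inequality in \eqref{flux}, this gives
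\[
\EE^2\les\sup_\Omega\Big|\int_\Omega F\,\TT\psi\,dV\Big|,
\]
where $\Omega$ ranges over these slabs and over the solid cones ending on $\Sigma_T$.
We move the derivative from $\psi$ to $F$ by applying the divergence theorem to
$F\psi\TT$. By \eqref{source} and \eqref{boot}, the new interior term is bounded by
\[
\iint|\psi|\big(|\pr F|+|\pr\phi||F|\big)\,dx\,dt
\les Z\big(\de^{-1}\|w\|_{L^2}+\|w\|_{L^\infty}\big)\les\de^{-1}Z .
\]
There is no boundary term on $\Sigma_T$. If $\Omega$ is a cone, the remaining boundary
term is bounded, using \eqref{trace}, by
\[
\iint r^2|F\psi|\,d\om\,dr
\les\int_0^T\|\psi(t)\|_{L^\infty}\|\nabla F(t)\|_{L^1}\,dt\les\de^{-1}Z .
\]
If $\Omega$ is a slab, it is bounded by
\[
\|\psi(t)\|_{L^6}\|F(t)\|_{L^{6/5}}\les\EE\,\de^{-1/2}w(t)\les\de^{-1}\EE .
\]
Thus $\EE^2\les\de^{-1}(Z+\EE)$. Inserting \eqref{Z} we get
$\EE^2\les\de^{-2}|\log\de|+\de^{-1}\EE$, and therefore
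\begin{equation}\label{dual}
\EE\les\de^{-1}|\log\de|^{1/2}.
\end{equation}

\medskip\noindent\textbf{Duality.}
Integrate \eqref{div} over $[0,T]\times\R^3$, for the pair $u,\psi$ and
$Y=|\det g|^{-1/2}\pr_\alpha$. The term $\Box\psi\,Yu\,dV$ equals
$F\pr_\alpha u\,dx\,dt$. The other terms, including the boundary term on $\Sigma_0$,
contribute $O(\EE\|u\|_E)$. Hence
\[
\Big|\iint f\,(\rho_\de*\pr_\alpha u)\,dx\,dt\Big|
=\Big|\iint F\,\pr_\alpha u\,dx\,dt\Big|\les\EE\,\|u\|_E .
\]
Using \eqref{dual} and taking the supremum over $f$, we find
\[
\|\rho_\de*\pr u\|_{L^2(I;L^\infty)}\les\de^{-1}|\log\de|^{1/2}\|u\|_E .
\]
The fundamental theorem of calculus and Minkowski's inequality give
\[
\|\pr u-\rho_\de*\pr u\|_{L^2(I;L^\infty)}\les\de\|\pr^2u\|_{L^2L^\infty}.
\]
It remains to treat $[0,T]\setminus I$, which has measure at most $2\de$. Comparing
$\pr u(t)$ with its averages over balls of radius $\de$, we have
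\[
\|\pr u(t)\|_{L^\infty}\les\de^{-3/2}\|\pr u(t)\|_{L^2}+\de\|\pr^2u(t)\|_{L^\infty}.
\]
So this set contributes $O(\de^{-1}\|u\|_E+\de\|\pr^2u\|_{L^2L^\infty})$. \qed

\section{Proof of the Representation Theorem}\label{s:rep}

We first record some identities which hold on any regular part of a cone. The metric
of $S_r$ is $\gamma=r^2h$. Its null second fundamental form is
$\chi_{AB}=g(D_AL,X_B)=\frac12\pr_r\gamma_{AB}$. Writing $\tau=h^{AB}\theta_{AB}$, we have
\begin{equation}\label{chi}
\chi=rh+r^2\theta,\qquad \tr_\gamma\chi=\frac2r+\tau,\qquad
|\chi|_\gamma^2=\frac2{r^2}+\frac{2\tau}r+|\theta|_h^2 .
\end{equation}
Since $g(L,\TT)=-1$, the vector $\Lb=2\TT-L$ is null and normal to $S_r$, with
$g(L,\Lb)=-2$. Put $\underline\chi_{AB}=g(D_A\Lb,X_B)$. As $|D\TT|\les|\pr\phi|$,
\[
\tr_\gamma\underline\chi=-\frac2r-\tau+O(|\pr\phi|).
\]
Pairing $D_L\Lb=2D_L\TT-\kappa L$ with $L$ and with $\Lb$ shows that
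$D_L\Lb=-\kappa\Lb+\xi$, where $\xi$ is tangent to $S_r$ and
$|\xi|_\gamma\les|\pr\phi|$. The part of $D_AX_B$ normal to $S_r$ is
$\frac12\chi_{AB}\Lb+\frac12\underline\chi_{AB}L$. Consequently
\begin{align*}
\Box\psi&=-D^2\psi(L,\Lb)+\gamma^{AB}D^2\psi(X_A,X_B)\\
&=-\pr_r(\Lb\psi)-\big(\kappa+\tfrac12\tr_\gamma\chi\big)\Lb\psi
+r^{-2}\Delta_h\psi-\tfrac12\tr_\gamma\underline\chi\;\pr_r\psi+\xi\psi .
\end{align*}

The transversal derivative $\Lb\psi$ is not controlled by the flux. We remove it
with an integrating factor. Let
\[
a=\exp\int_0^r\big(\kappa+\tfrac12\tau\big),\qquad
\tilde a=\exp\int_0^r\big(\kappa-\tfrac12\tau\big).
\]
By the Cone Theorem and the algebra property of $W$, both exponents have $W$ norm
$O(r\langle\Theta\rangle)$, and $r\langle\Theta\rangle\les1$. Hence
\begin{equation}\label{amplitude}
a\approx1,\qquad
\|a-1\|_{L^\infty(\Sp)}+\|\no\tilde a\|_{L^2(\Sp)}\les r\langle\Theta\rangle .
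\end{equation}
Since $\pr_r(ra)=ra(\kappa+\frac12\tr_\gamma\chi)$, multiplication by $ra$ gives
\begin{equation}\label{kirchhoff}
ra\,\Box\psi=\pr_r\big(\psi-ra\,\Lb\psi\big)+\frac ar\Delta_h\psi
+\frac{a-1}r\,r\pr_r\psi+O\big(\Theta\,|\bar\pr\psi|\big).
\end{equation}
The area element satisfies $\pr_r\,d\mu_h=\tau\,d\mu_h$, so that
$a\,d\om=\tilde a\,d\mu_h$. Integrating by parts once on the sphere and using
\eqref{amplitude},
\[
\Big|\int_\Sp\frac ar\Delta_h\psi\,d\om\Big|
=\frac1r\Big|\int_\Sp h^{AB}\pr_A\tilde a\,\pr_B\psi\,d\mu_h\Big|
\les\langle\Theta\rangle\,\|\bar\pr\psi\|_{L^2(\Sp)} .
\]
Now integrate \eqref{kirchhoff} over $[0,r_*]\times\Sp$. The total derivative
contributes $-4\pi\psi(p)$, and we obtain
\[
\Big|4\pi\psi(p)+\int_0^{r_*}\!\!\int_\Sp ra\,\Box\psi\,d\om\,dr\Big|
\les\int_0^{r_*}\big(\Theta+\langle\Theta\rangle\big)\|\bar\pr\psi\|_{L^2(\Sp)}\,dr .
\]
The right side is $O(\FF_p[\psi])$ by the Cauchy--Schwarz and Hardy inequalities and
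the Cone Theorem. \qed

\section{Proof of the Cone Theorem}\label{s:cone}

The left side of \eqref{regular} is continuous in $r$ and vanishes at $r=0$. So it
suffices to assume that the cone is regular up to some $r_1\le r_*$, to prove
$\int_0^{r_1}\Theta^2\les1$, and to improve $\eta$ to $\eta/2$ in \eqref{regular}.
We work on $0<r\le r_1$, with constants independent of $r_1$ and of small $\eta$.

By \eqref{regular} we have $|X_A|\les r$. Moreover $h$, $h^{-1}$ and every fixed smooth
function of $(\phi,L)$ are bounded in $W$. We call an expression \emph{linear} or
\emph{quadratic} if it is a linear or quadratic form in $\pr\phi$ with coefficients
smooth in $(\phi,L)$. Its $W$ norm is then $O(G)$ or $O(G^2)$, respectively. By
\eqref{geodesic}, $\kappa$ and $\pr_rL$ are linear, and so is
$\pr_r\phi=L^\alpha\pr_\alpha\phi$.

\medskip\noindent\textbf{Estimate for $\pr\phi$.}
Let $u=\pr_i\phi_\la$ with $i\in\{1,2,3\}$. By \eqref{flux} and \eqref{bg2}, and by
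$|\bar\pr u|\les|\pr u|$ and \eqref{bg3},
\[
\|\bar\pr u\|_{L^2_rL^2_\om}\les\la^{2-s},\qquad
\|\bar\pr u\|_{L^2_rL^\infty_\om}\les\la .
\]
H\"older's inequality then gives
\[
\|\bar\pr u\|_{L^2_rL^s_\om}\les(\la^{2-s})^{2/s}\la^{1-2/s}=\la^{-(s-2)/s}.
\]
Summing over $\la$ we get $\|\bar\pr\,\pr_i\phi\|_{L^2_rL^s_\om}\les1$. For the time
derivative we evaluate $X_A^\alpha L^\beta\pr_\alpha\pr_\beta\phi$ in two ways:
\[
\pr_A(\pr_t\phi)+L^i\pr_A(\pr_i\phi)=X_A^i\,\pr_r(\pr_i\phi).
\]
Thus $|\no\pr_t\phi|\les\sum_i|\bar\pr\,\pr_i\phi|$. Together with \eqref{boot} this proves
\begin{equation}\label{G}
\int_0^{r_1}G^2\,dr\les1 .
\end{equation}
Next, \eqref{trace} with $f=|\pr\phi|^4$ and \eqref{bg1} give
\[
r^2\|\pr\phi\|_{L^4(\Sp)}^4\les
\|\pr\phi\|_{L^6(\R^3)}^3\|\nabla\pr\phi\|_{L^2(\R^3)}\les1 .
\]
Since $s\le4$, it follows that
\begin{equation}\label{small}
r\|\pr\phi\|_{L^s(\Sp)}\les T^{1/2}.
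\end{equation}

\medskip\noindent\textbf{Estimate for $\tau$.}
Let $\mathbf R$ be the curvature tensor of $g$. From $D_LL=\kappa L$ and
$D_LX_A=D_AL$ we get
\[
\pr_r\chi_{AB}=\kappa\chi_{AB}+\gamma^{CC'}\chi_{AC}\chi_{BC'}
+g(\mathbf R(L,X_A)L,X_B).
\]
Taking the trace gives the Raychaudhuri equation
\begin{equation}\label{ray}
\pr_r\tr_\gamma\chi+|\chi|_\gamma^2=\kappa\tr_\gamma\chi-\Ric(L,L).
\end{equation}
With $\Gamma_\mu=g_{\mu\nu}g^{\alpha\beta}\Gamma^\nu_{\alpha\beta}$, the coordinate
expression of the Ricci tensor is
\[
\Ric_{\mu\nu}=-\tfrac12g^{\alpha\beta}\pr_\alpha\pr_\beta g_{\mu\nu}
+\tfrac12(\pr_\mu\Gamma_\nu+\pr_\nu\Gamma_\mu)+\text{quadratic}.
\]
The first term is also quadratic, by the chain rule and \eqref{system}. Since
$\pr_rL$ is linear, we obtain the decomposition of \cite{KR0},
\[
\Ric(L,L)=\pr_rV+q,
\]
where $V=L^\mu\Gamma_\mu$ is linear and $q$ is quadratic. By \eqref{chi}, equation
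\eqref{ray} becomes
\[
\pr_r\big(r^2(\tau+V)\big)=2r(\kappa+V)+r^2\big(\kappa\tau-|\theta|_h^2-q\big).
\]
The function $\tau+V$ is smooth up to $r=0$. Integrating from $0$ and taking $W$
norms, we find
\begin{equation}\label{tau}
\|\tau\|_W\les G+\langle G\rangle+y,\qquad y(r):=\int_0^r\Theta^2 .
\end{equation}

\medskip\noindent\textbf{Estimate for $\theta$.}
The vector $D_BL$ is orthogonal to $L$, so
$D_BL=\gamma^{CC'}\chi_{BC}X_{C'}+\zeta_BL$ for some one-form $\zeta$. The time
component of this identity gives $\zeta_B=\Gamma^0_{\alpha\beta}X_B^\alpha L^\beta$,
so $|\zeta|\les r|\pr\phi|$. Apply $D_A$, pair with $X_C$, and antisymmetrize in $A,B$.
The result is the Codazzi equation
\[
r^2\big(\nabla^h_A\theta_{BC}-\nabla^h_B\theta_{AC}\big)
=g(\mathbf R(X_A,X_B)L,X_C)+\zeta_A\chi_{BC}-\zeta_B\chi_{AC},
\]
where $\nabla^h$ is the common connection of $h$ and $\gamma$. The curvature term
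contains only angular derivatives of $\Gamma$:
\[
(\mathbf R(X_A,X_B)L)^\mu=\big(X_B^\alpha\,\pr_A\Gamma^\mu_{\alpha\nu}
-X_A^\alpha\,\pr_B\Gamma^\mu_{\alpha\nu}\big)L^\nu+O(r^2|\pr\phi|^2).
\]
Since $|\pr_A\Gamma|\les|\no\pr\phi|+r|\pr\phi|^2$, we conclude that
\[
|\nabla^h_A\theta_{BC}-\nabla^h_B\theta_{AC}|
\les|\no\pr\phi|+|\pr\phi|+r|\pr\phi|\big(|\pr\phi|+|\theta|\big).
\]
By \eqref{small}, the $L^s(\Sp)$ norm of the right side is $O(G+T^{1/2}\Theta)$.

On the round sphere every symmetric two-tensor satisfies
\begin{equation}\label{elliptic}
\|\theta\|_W\les\|\no_A\theta_{BC}-\no_B\theta_{AC}\|_{L^s}+\|\tr_{\ho}\theta\|_W .
\end{equation}
Indeed, contracting in $A,C$ gives
$\operatorname{div}\hat\theta-\frac12\no\tr_{\ho}\theta$, where $\hat\theta$ is the
traceless part. The divergence on traceless symmetric tensors is elliptic, being the
Cauchy--Riemann operator in a conformal chart. It is injective, because $\Sp$ carries
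no nonzero holomorphic quadratic differential. The standard $L^s$ elliptic estimate
therefore reads $\|\hat\theta\|_W\les\|\operatorname{div}\hat\theta\|_{L^s}$, and
\eqref{elliptic} follows.

By \eqref{regular},
\[
\|(\nabla^h-\no)\theta\|_{L^s}+\|\tau-\tr_{\ho}\theta\|_W
\les\|h-\ho\|_W\|\theta\|_W\le\eta\,\Theta .
\]
Combining these bounds with \eqref{tau}, we arrive at
\[
\Theta\les G+\langle G\rangle+y+(\eta+T^{1/2})\,\Theta .
\]
We now fix $\eta$ so small that, for small $T$, the last term can be absorbed.

\medskip\noindent\textbf{Conclusion.}
Square the resulting inequality and integrate. By \eqref{G}, Hardy's inequality and
the monotonicity of $y$,
\[
y(r)\le C\big(1+T\,y(r)^2\big),\qquad 0\le r\le r_1 .
\]
If $4C^2T<1$, this excludes the value $y=2C$. Since $y$ is continuous and $y(0)=0$,
we get $y(r_1)<2C$. Finally, $\pr_rh=2\theta$, $\pr_rL$ and $\pr_r\phi$ have $W$ norm
$O(\Theta)$. So the left side of \eqref{regular} is
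$O(\int_0^r\Theta)=O(T^{1/2})$, which is less than $\eta/2$ for small $T$. \qed

\section{Proof of the reduction steps}\label{s:steps}

\subsection{Proof of Proposition \ref{background}}
This is the usual Littlewood--Paley commutator argument. Since $g^{00}=-1$, we can write
\[
g^{\alpha\beta}\pr_\alpha\pr_\beta=-\pr_t^2+b\cdot\nabla\pr,\qquad b=b(\phi).
\]
Put $v=\pr\phi$, and let $\Pi_\la$ denote either $P_\la$ or $\la^{-1}\pr_jP_\la$. Then
\[
g^{\alpha\beta}\pr_\alpha\pr_\beta\Pi_\la\phi=\Pi_\la N+[b,\Pi_\la]\nabla v .
\]
Let $b'=P_{\le\la/16}b$, $b''=b-b'$ and $\tilde v=\sum_{\la/4\le\mu\le4\la}P_\mu v$.
In view of the Fourier supports,
\[
[b,\Pi_\la]\nabla v=[b',\Pi_\la]\nabla\tilde v+b''\,\Pi_\la\nabla\tilde v
-\Pi_\la\nabla(b''v)+\Pi_\la(\nabla b''\,v).
\]
The kernel of $\Pi_\la$ has first absolute moment $O(\la^{-1})$, so $[b',\Pi_\la]$ has
norm $O(\la^{-1}\|\nabla b\|_{L^\infty})$ on $L^2$. We also have
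\[
\|b''\|_{L^\infty}\les\la^{-1}\|\nabla b\|_{L^\infty},\qquad
\|b''\|_{L^2}\les\la^{-1}\|\nabla b''\|_{L^2},\qquad |\nabla b|\les|v| .
\]
Using \eqref{box}, we obtain at each time
\[
\|\Box\Pi_\la\phi\|_{L^2}\les\|\Pi_\la N\|_{L^2}
+\|v\|_{L^\infty}\big(\|\tilde v\|_{L^2}+\|\nabla b''\|_{L^2}\big).
\]
Let $\si\ge2$. Since $b''$ has frequencies $|\xi|\ge\la/16$, Plancherel's theorem gives
$\sum_\la\la^{2\si-2}\|\nabla b''\|_{L^2}^2\les_\si\|\nabla b\|_{H^{\si-1}}^2$.
The Moser inequalities (see \cite[Chapter 13]{Tay}) state that, for $k>0$ and
smooth $H$,
\[
\|f_1f_2\|_{\dot H^k}\les_k\|f_1\|_{L^\infty}\|f_2\|_{\dot H^k}
+\|f_2\|_{L^\infty}\|f_1\|_{\dot H^k},\qquad
\|H(\phi)-H(0)\|_{\dot H^k}\les_{k,H}\|\phi\|_{\dot H^k}.
\]
For $1\le k\le\si$ we have $\|\phi\|_{\dot H^k}\le\|v\|_{H^{\si-1}}$. Hence
\[
\|\nabla b\|_{H^{\si-1}}\les_\si\|v\|_{H^{\si-1}},\qquad
\|N\|_{H^{\si-1}}\les_\si\big(\|v\|_{L^\infty}+\|v\|_{L^\infty}^2\big)\|v\|_{H^{\si-1}},
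\]
and therefore
\begin{equation}\label{commuted}
\Big(\sum_\la\la^{2\si-2}\|\Box\Pi_\la\phi\|_{L^2}^2\Big)^{1/2}
\les_\si\big(1+\|v\|_{L^\infty}^2\big)\|v\|_{H^{\si-1}} .
\end{equation}
Apply \eqref{energy} to $\la^{\si-1}\phi_\la$ and take the $\ell^2$ norm in $\la$. Then
\eqref{commuted}, \eqref{boot} and Gronwall's inequality give \eqref{bg1}. The
estimate \eqref{bg2} follows from \eqref{bg1} and \eqref{commuted} with $\si=s$.

For \eqref{bg3}, Bernstein's inequality gives
$\|\nabla\pr\phi_\la\|_{L^\infty}\les\la\|v\|_{L^\infty}$. The equation gives
$\pr_t^2\phi=\nabla\cdot(bv)+O(|v|^2)$, so that
\[
\|\pr_t^2\phi_\la\|_{L^\infty}\les\la\|v\|_{L^\infty}+\la\big\||v|^2\big\|_{L^3}
\les\la\|v\|_{L^\infty}\big(1+\|v\|_{H^1}\big).
\]
Now \eqref{bg3} follows from \eqref{bg1} and \eqref{boot}. \qed

\subsection{Proof of the Main Theorem for smooth data}
Let the data be in $C_c^\infty$, and let $T_*$ be as in Section \ref{s:reduction}. The
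norm $\|\pr\phi\|_{L^2([0,T];L^\infty)}$ is continuous in $T$ and vanishes at $T=0$.
Since \eqref{boot} implies \eqref{improved}, it holds on every interval of existence
$[0,T]\subset[0,T_*]$. On such intervals $\phi$ takes values in $K'$ and satisfies
\eqref{bg1}, with constants independent of $T$. By Theorem \ref{classical} the solution
therefore extends to $[0,T_*]$, with the stated bounds.

\subsection{Proof of the Main Theorem for classical data}
Let $\phi$ be a classical solution as in the Main Theorem, with
$\pr\phi(0)\in H^{\si_0-1}$ for some $\si_0>5/2$. Since $\phi(0)$ tends to $0$ at infinity
and has gradient in $L^2$, it lies in $L^6$. By cutting off and mollifying we obtain
$C_c^\infty$ data such that $\phi^n(0)\to\phi(0)$ uniformly and
$\pr\phi^n(0)\to\pr\phi(0)$ in $H^{\si_0-1}$. These data need not satisfy any constraint.
Enlarge $K$ slightly and replace $M$ by $2M$. For large $n$ the solutions $\phi^n$ then
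exist on $[0,T_*]$, take values in $K'$, and satisfy \eqref{boot} and \eqref{bg1}.

Let $[0,T]\subset[0,T_*]$ be an interval on which $\phi$ exists with
$\pr\phi\in C([0,T];H^{\si_0-1})$. The difference $z=\phi^n-\phi$ satisfies
\[
|g^{\alpha\beta}(\phi^n)\pr_\alpha\pr_\beta z|\le
C|z|\big(|\nabla\pr\phi|+|\pr\phi|^2\big)+C|\pr z|\big(|\pr\phi|+|\pr\phi^n|\big),
\]
where $C$ may depend on $\phi$ but not on $n$. As $\si_0>5/2$, the first bracket is
bounded in $L^\infty L^3$ and the second in $L^\infty L^\infty$. Also
$\|z\|_{L^6}\les\|\nabla z\|_{L^2}$. So \eqref{box} and \eqref{energy} for the metric
$g(\phi^n)$, together with Gronwall's inequality, show that $\pr z\to0$ in $L^\infty L^2$.
By interpolation, $z$ and $\pr z$ tend to $0$ uniformly.

It follows that $\phi$ takes values in $K'$ and satisfies \eqref{boot}, as well as
\eqref{bg1} for $2\le\si\le\si_0$, with constants independent of $T$. Theorem
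\ref{classical} now extends $\phi$ to $[0,T_*]$. Since $\si_0$ may be any exponent above
$5/2$ for which the data have finite norm, the Main Theorem is proved. \qed

\begin{thebibliography}{KRS}
\bibitem[BC]{BC} H. Bahouri and J.-Y. Chemin, \emph{\'Equations d'ondes quasilin\'eaires
et estimations de Strichartz}, Amer. J. Math. 121 (1999), 1337--1377.

\bibitem[CB]{CB} Y. Four\`es-Bruhat (Choquet-Bruhat), \emph{Th\'eor\`eme d'existence pour
certains syst\`emes d'\'equations aux d\'eriv\'ees partielles non lin\'eaires}, Acta Math.
88 (1952), 141--225.

\bibitem[CK]{CK} D. Christodoulou and S. Klainerman, \emph{The global nonlinear stability
of the Minkowski space}, Princeton University Press, 1993.

\bibitem[EM]{EM} D. Eardley and V. Moncrief, \emph{The global existence of
Yang--Mills--Higgs fields in 4-dimensional Minkowski space, I, II}, Comm. Math. Phys. 83
(1982), 171--212.

\bibitem[Ha]{Ha} S. Hadama, \emph{An alternative proof of the Keel--Tao endpoint
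Strichartz estimates}, arXiv:2610.40434.

\bibitem[HKM]{HKM} T. Hughes, T. Kato and J. Marsden, \emph{Well-posed quasi-linear
second-order hyperbolic systems with applications to nonlinear elastodynamics and general
relativity}, Arch. Rational Mech. Anal. 63 (1977), 273--294.

\bibitem[Kl]{Kl} S. Klainerman, \emph{A commuting vectorfields approach to Strichartz-type
inequalities and applications to quasi-linear wave equations}, Int. Math. Res. Not.
(2001), 221--274.

\bibitem[KR0]{KR0} S. Klainerman and I. Rodnianski, \emph{Improved local well-posedness
for quasilinear wave equations in dimension three}, Duke Math. J. 117 (2003), 1--124.

\bibitem[KR1]{KR1} S. Klainerman and I. Rodnianski, \emph{Rough solutions of the
Einstein-vacuum equations}, Ann. of Math. 161 (2005), 1143--1193; arXiv:math/0109173.

\bibitem[KR2]{KR2} S. Klainerman and I. Rodnianski, \emph{The causal structure of
microlocalized rough Einstein metrics}, Ann. of Math. 161 (2005), 1195--1243.

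\bibitem[KR3]{KR3} S. Klainerman and I. Rodnianski, \emph{Ricci defects of microlocalized
Einstein metrics}, J. Hyperbolic Differ. Equ. 1 (2004), 85--113.

\bibitem[KR4]{KR4} S. Klainerman and I. Rodnianski, \emph{A Kirchoff--Sobolev parametrix
for the wave equation and applications}, J. Hyperbolic Differ. Equ. 4 (2007), 401--433;
arXiv:math/0603009.

\bibitem[KR5]{KR5} S. Klainerman and I. Rodnianski, \emph{On the breakdown criterion in
general relativity}, J. Amer. Math. Soc. 23 (2010), 345--382; arXiv:0801.1709.

\bibitem[KRS]{KRS} S. Klainerman, I. Rodnianski and J. Szeftel, \emph{The bounded $L^2$
curvature conjecture}, Invent. Math. 202 (2015), 91--216.

\bibitem[Li]{Li} H. Lindblad, \emph{Counterexamples to local existence for quasilinear wave
equations}, Math. Res. Lett. 5 (1998), 605--622.

\bibitem[ST]{ST} H. Smith and D. Tataru, \emph{Sharp local well-posedness results for the
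nonlinear wave equation}, Ann. of Math. 162 (2005), 291--366.

\bibitem[So]{So} S. Sobolev, \emph{M\'ethode nouvelle \`a r\'esoudre le probl\`eme de Cauchy
pour les \'equations lin\'eaires hyperboliques normales}, Mat. Sb. 1 (43) (1936), 39--72.

\bibitem[Ta]{Ta} D. Tataru, \emph{Strichartz estimates for second order hyperbolic operators
with nonsmooth coefficients III}, J. Amer. Math. Soc. 15 (2002), 419--442.

\bibitem[Tay]{Tay} M. Taylor, \emph{Partial differential equations III: Nonlinear
equations}, second edition, Springer, 2011.

\bibitem[W1]{W1} Q. Wang, \emph{Rough solutions of Einstein vacuum equations in CMCSH
gauge}, Comm. Math. Phys. 328 (2014), 1275--1340; arXiv:1201.0049.

\bibitem[W2]{W2} Q. Wang, \emph{A geometric approach for sharp local well-posedness of
quasilinear wave equations}, Ann. PDE 3 (2017), article 12; arXiv:1408.3780.
\end{thebibliography}
\end{document}
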